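\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\hor}{\mathrm{hor}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ent}{Ent}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\title[Einstein metrics on mapping tori]{Construction of Einstein metrics \\ on mapping tori and fibered powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

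\begin{abstract}
Let $\varphi$ be a pseudo-Anosov diffeomorphism of a closed surface $\Sigma$. We prove that the mapping torus of $\varphi\times\dots\times\varphi$ on $\Sigma^m$ carries an Einstein metric for all large $m$. For $m=1$ the same statement is Thurston's hyperbolization theorem for fibered $3$-manifolds. More generally, every closed nondegenerate minimal submanifold of a smooth moduli space of stable negative Einstein metrics gives rise to closed Einstein manifolds.
\end{abstract}
\maketitle

\section{Introduction}
Two of Thurston's constructions of closed hyperbolic $3$-manifolds are Dehn filling and the hyperbolization of pseudo-Anosov mapping tori (\cite{Thu}). Anderson and Bamler extended the first to Einstein metrics in higher dimensions (\cite{And}, \cite{Bam}). In this paper we extend the second.

The manifolds in question are fibered powers. Let $E\to B$ be a bundle of closed connected manifolds with fiber $F$ and $\dim B\ge1$, and set
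\[ M_m=E\times_B\dots\times_BE\qquad(m\text{ factors}). \]
This is a bundle over $B$ with fiber $F^m$. Assume that each fiber of $E$ carries a metric $h$ with $\Ric_h=-h$, depending smoothly on the base point, which is linearly stable and has unobstructed deformations. We call such metrics \emph{regular} (see subsection \ref{subsec:moduli}). Hyperbolic surfaces are examples, and so are negative K\"ahler-Einstein manifolds with unobstructed complex deformations. The regular metrics on $F$ form a moduli space $\cE$, a Riemannian orbifold under the $L^2$-metric, and the family $E$ defines a map $B\to\cE$.

\begin{Theorem}\label{Thm:main}
Assume that $B\to\cE$ is a minimal immersion without nontrivial normal Jacobi fields. Then there is an $m_0$ such that for all $m\ge m_0$ the manifold $M_m$ carries a metric $g_m$ with $\Ric_{g_m}=-g_m$.

Moreover, $g_m$ is invariant under permutations of the factors, and if $\gamma$ denotes the metric induced on $B$ by \eqref{eq:L2}, then
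\[ \vol(M_m,g_m)=(1+o(1))\,m^{\frac12\dim B}\,\vol(B,\gamma)\,\vol(F,h)^m\qquad\text{as } m\to\infty. \]
\end{Theorem}

A pseudo-Anosov class determines a closed Weil-Petersson geodesic, and this geodesic always satisfies the hypothesis. So we obtain:

\begin{Corollary}\label{Cor:tori}
Let $\varphi$ be a diffeomorphism in a pseudo-Anosov class of a closed oriented surface $\Sigma$ of genus at least $2$. For all large $m$, the mapping torus of $\varphi\times\dots\times\varphi:\Sigma^m\to\Sigma^m$ carries an Einstein metric with $\Ric=-g$. Its volume is asymptotic to $\sqrt m\,\ell(\varphi)\,(2\pi|\chi(\Sigma)|)^m$, where $\ell(\varphi)$ is the Weil-Petersson translation length of $\varphi$ in the normalization \eqref{eq:L2}.
\end{Corollary}

These manifolds are aspherical and of odd dimension. No finite cover of one of them is homotopy equivalent to a product or to a locally symmetric manifold (Lemma \ref{Lem:group}). As far as we know, the closed Einstein manifolds of negative scalar curvature in the literature are, up to products and finite covers, locally symmetric, K\"ahler, or obtained from a hyperbolic manifold by Dehn filling or branched covering (\cite{And}, \cite{Bam}, \cite{FP}, \cite{HJ}; see also \cite{LeB}). The volume formula should be compared with Brock's theorem that for $m=1$ the volume is comparable to $\ell(\varphi)$ (\cite{Bro}).

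The proof involves no gluing, and its small parameter is $1/m$. If a fiber moves through moduli space, it produces negative Ricci curvature in the direction of motion, equal to minus the squared norm of its second fundamental form. In a hyperbolic mapping torus a single surface has to supply this curvature, so it moves at a definite speed. If $m$ surfaces share the task, each of them moves at speed about $m^{-1/2}$ and stays almost hyperbolic. The Einstein equation along $B$ then reduces to a linear equation on one fiber, and the obstruction to solving the Einstein equation along the fibers is the mean curvature of $B$ in $\cE$.

The difficulty is that the dimension grows as the error decreases. The usual Sobolev constants deteriorate exponentially in $m$, while each correction of the approximate metric gains only a factor $1/m$. We deal with this in two steps. We introduce a calculus of tensors which depend only weakly on each single factor, and use it to solve the Einstein equation up to an error $m^{-N}$ for any $N$. Then we show that, off a space of fixed dimension, the inverse of the linearized equation is bounded by a fixed power of $m$. Here the logarithmic Sobolev inequality, whose constant is the same for $F^m$ as for $F$, takes the place of the Sobolev inequality.

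Several ingredients come from earlier work. The horizontal lifts and equation \eqref{eq:psi} are the real analogues of those used by Wolpert and Schumacher for the relative canonical bundle (\cite{Wol}, \cite{Sch}). Metrics of the same shape on $3$-dimensional mapping tori were recently studied by Rudd in connection with scalar curvature (\cite{Rud}). That high fibered powers of a varying family become more negatively curved is a known principle in algebraic geometry (\cite{CHM}). Large dimension is a familiar expansion parameter in general relativity (\cite{EST}). The iteration in subsection \ref{subsec:sup} is due to Gross (\cite{Gro}), and beating a polynomial loss by an expansion of high order is a standard device in singular perturbation theory (see \cite{MM}). As in \cite{Bam}, the variations which only change the moduli of the fibers have to be treated separately.

Our $m_0$ depends on $\varphi$. We do not know whether it can be chosen independently of $\varphi$, or whether Corollary \ref{Cor:tori} holds for every $m$.

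Section \ref{sec:prel} collects background material and deduces the Corollary. In section \ref{sec:constr} we write down the almost Einstein metric, and in section \ref{sec:orders} we set up the calculus. Section \ref{sec:ift} proves Theorem \ref{Thm:main} from two propositions, which are established in sections \ref{sec:linear} and \ref{sec:formal}.

\section{Preliminaries}\label{sec:prel}
\subsection{The Einstein operator}
Our sign convention is $\Ric_{\mu\nu}=g^{\lambda\omega}R_{\mu\lambda\nu\omega}$. For a symmetric $2$-tensor $k$ we set
\[ \Ro(k)_{\mu\nu}=R_{\mu\lambda\nu\omega}k^{\lambda\omega},\qquad L_gk=\nabla^*\nabla k-2\Ro(k). \]
If $g'=g+k$ is a metric, let $W^\mu=g'^{\lambda\omega}(\Gamma'-\Gamma)^\mu_{\lambda\omega}$ be DeTurck's vector field and define
\[ \Phi_g(k)=2\Ric_{g'}+2g'-\mathcal L_Wg'. \]
By \cite[Lemma 2.1]{Shi}, with $\nabla$ and $R$ belonging to $g$,
\begin{equation}\label{eq:Shi}
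\begin{split}
\Phi_g(k)_{\mu\nu}={}&-g'^{\lambda\omega}\nabla_\lambda\nabla_\omega k_{\mu\nu}+g'^{\lambda\omega}\big(g'_{\mu\rho}R_{\nu\lambda}{}^\rho{}_\omega+g'_{\nu\rho}R_{\mu\lambda}{}^\rho{}_\omega\big)\\
&+2g'_{\mu\nu}+(\nabla k*\nabla k)_{\mu\nu}.
\end{split}
\end{equation}
The last expression is a sum of five terms whose coefficients do not depend on the dimension. In each of them, each factor $\nabla k$ carries one free index, and its other two indices are contracted by $g'^{-1}$ with those of the other factor.

\begin{Lemma}\label{Lem:soliton}
On a closed manifold, $\Phi_g(k)=0$ implies $\Ric_{g'}=-g'$.
\end{Lemma}
\begin{proof}
The equation says that $g'$ is an expanding Ricci soliton, and closed expanding solitons are Einstein (\cite{Ive}). Integrating the trace of the equation determines the constant.
\end{proof}

\subsection{The moduli space}\label{subsec:moduli}
Let $F$ be closed and connected and let $\Ric_h=-h$. Then $h$ has no nonzero Killing fields, and in particular no nonzero parallel $1$-forms. The elements of $\ker L_h$ are trace free and divergence free. Every solution of the linearized Einstein equation is the sum of an element of $\ker L_h$ and a Lie derivative of $h$ (see \cite[Chapter 12]{Bes}).

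We call $h$ \emph{regular} if $L_h\ge0$ and every element of $\ker L_h$ is tangent to a curve of Einstein metrics. By Koiso's theorem (\cite{Koi}), the Einstein metrics with constant $-1$ in a slice through $h$ form an analytic subset of a finite dimensional manifold with tangent space $\ker L_h$. If $h$ is regular, they fill out this manifold near $h$, and they are again regular. So the regular metrics modulo diffeomorphisms form an orbifold $\cE$ with tangent spaces $\ker L_h$. The volume of $h$ is locally constant on $\cE$. We give $\cE$ the metric
\begin{equation}\label{eq:L2}
(\kappa,\kappa')=\tfrac14\fint_F\langle\kappa,\kappa'\rangle .
\end{equation}
For the regularity of K\"ahler-Einstein metrics with unobstructed complex deformations see \cite{Koi} and \cite{DWW}.

\subsection{Families}\label{subsec:families}
Let $E\to B$ be a bundle with regular metrics $h$ on its fibers, and let $\cK\to B$ be the vector bundle with fibers $\ker L_h$. Each vector field $X$ on $B$ has a unique lift to $E$ along which the Lie derivative $\dot h_X$ of $h$ lies in $\cK$. This defines the \emph{horizontal distribution}. We write $e_\alpha$ for the lifts of coordinate fields of $B$. Since $\dot h_\alpha$ is trace free, the $e_\alpha$ preserve the volume forms of the fibers. Hence the vertical fields $[e_\alpha,e_\beta]$ are divergence free.

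The differential of $B\to\cE$ is $X\mapsto\dot h_X$, and we assume that it is injective. Set
\[ q_{\alpha\beta}=\tfrac14\langle\dot h_\alpha,\dot h_\beta\rangle,\qquad\gamma_{\alpha\beta}=\fint_Fq_{\alpha\beta}. \]
Then $\gamma$ is the induced metric. We split $\kappa=\kappa^\top+\kappa^\perp$ according to $\cK=TB\oplus\cN$. For vertical $2$-tensors put
\[ \cD_\alpha\kappa=\mathcal L_{e_\alpha}\kappa-\tfrac12(\dot h_\alpha\circ\kappa+\kappa\circ\dot h_\alpha). \]
By Ebin's formula for the connection of the $L^2$-metric (\cite{Ebi}), the Levi-Civita connection of $\cE$ is $\cD$ followed by the orthogonal projection to $\cK$. So the mean curvature vector of $B$ is
\begin{equation}\label{eq:H}
H=\operatorname{proj}_{\cK}\Big(\gamma^{\alpha\beta}\big(\cD_\alpha\dot h_\beta-\Gamma(\gamma)^\delta_{\alpha\beta}\,\dot h_\delta\big)\Big).
\end{equation}

A $C^1$-small section $\xi$ of $\cN$ defines a new family of regular metrics on the same bundle $E$. Over $y\in B$ we follow the geodesic of $\cE$ with initial velocity $\xi(y)$ for unit time, lifted to a curve of metrics with divergence free velocity. We identify the normal bundle of the new family with $\cN$ by parallel transport and projection. Its mean curvature $H(\xi)$ is then a second order differential operator on sections of $\cN$. The hypothesis of Theorem \ref{Thm:main} says that $H(0)=0$ and that the elliptic self-adjoint operator $J=dH_0$ is invertible.

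\subsection{Hyperbolic surfaces}
For a hyperbolic surface the Weitzenb\"ock formula gives $L_h\ge0$, and $\ker L_h$ consists of the real parts of holomorphic quadratic differentials. So hyperbolic metrics are regular, and \eqref{eq:L2} is a multiple of the Weil-Petersson metric.

\begin{proof}[Proof of Corollary \ref{Cor:tori}]
By \cite[Theorem 1.1]{DW}, $\varphi$ translates a complete Weil-Petersson geodesic in Teichm\"uller space. Restrict the universal curve to this geodesic and divide by $\varphi$. The result is a family $E\to S^1$ whose fibered powers are the mapping tori in question. The Weil-Petersson metric has negative sectional curvature (\cite{Tro}, \cite{Wol}), so the closed geodesic has no periodic normal Jacobi fields. Now apply Theorem \ref{Thm:main}.
\end{proof}

\begin{Lemma}\label{Lem:group}
For $m\ge2$, no finite cover of one of these mapping tori is homotopy equivalent to a nontrivial product of closed manifolds or to a closed locally symmetric manifold.
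\end{Lemma}
\begin{proof}
Let $\Gamma$ have finite index in $\pi_1(\Sigma)^m\rtimes\IZ$, and let $\Gamma_i$ be its intersection with the $i$-th copy of $\pi_1(\Sigma)$. As $\varphi$ has infinite order, the centralizer of $\Gamma_i$ is the product of the other copies. Suppose that $\Gamma=P\times Q$ with $P,Q\ne1$. Two commuting normal subgroups of a surface group cannot both be nontrivial, so each $\Gamma_i$ is centralized by $P$ or by $Q$. Neither centralizes all $\Gamma_i$. Hence each centralizes some $\Gamma_i$, and $\Gamma\subset\pi_1(\Sigma)^m$, which is absurd. Similarly, an abelian normal subgroup of $\Gamma$ centralizes all $\Gamma_i$ and is trivial.

So an aspherical locally symmetric manifold with fundamental group $\Gamma$ would be irreducible and of noncompact type. Rank one is excluded by $\IZ^2\subset\Gamma$. Higher rank is excluded by $b_1(\Gamma)>0$ and Margulis' normal subgroup theorem.
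\end{proof}

\section{The construction process}\label{sec:constr}
Consider any family as in subsection \ref{subsec:families}, not necessarily minimal. We write $M=M_m$ and $\eps=m^{-1/2}$, and denote points of $M$ by $(x_1,\dots,x_m)$. For a covariant tensor $t$ on $E$, let $\widehat t$ be the sum of its pull-backs under the $m$ projections $M\to E$. Vertical and horizontal tensors are extended by zero on the complementary distribution. A tensor on $M$ is \emph{invariant} if it is invariant under permutations of the factors.

Let $\Delta\le0$ be the Laplacian of the fibers, in $E$ or in $M$. Define a horizontal symmetric $2$-tensor $\psi$ on $E$ by
\begin{equation}\label{eq:psi}
-\tfrac12\Delta\psi_{\alpha\beta}+\psi_{\alpha\beta}=q_{\alpha\beta}.
\end{equation}
For $X\ne0$ the function $q(X,X)$ is nonnegative and not identically zero. So $\psi$ is positive definite by the strong maximum principle. Its fiber average is $\gamma$. The almost Einstein metric is
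\begin{equation}\label{eq:g}
g=\widehat h+G,\qquad G=\widehat\psi,\qquad\text{so that}\qquad\tfrac12\Delta G+\widehat q=G.
\end{equation}
Note that $G/m$ is uniformly equivalent to $\gamma$. The volume density of $g$ with respect to $\widehat h+m\gamma$ is $\theta=(\det G/\det(m\gamma))^{1/2}$. Since $G/m$ is the average of $m$ independent random variables with mean $\gamma$, we have
\begin{equation}\label{eq:theta}
C^{-1}\le\theta\le C,\qquad\fint_{F^m}(\theta-1)^2\le C\eps^2.
\end{equation}
Here and below, $C$ and $c$ are positive constants independent of $m$.

Fix a finite atlas of $B$ which trivializes $E$, and a finite atlas of $F$, both with slightly shrunken charts. We use the local frames on $M$ which consist of the horizontal lifts $e_\alpha$ and the coordinate fields $e_a$ of the $m$ factors. The indices $\alpha,\beta,\delta$ are horizontal and $a,b,c,d$ are vertical. Each vertical index belongs to one factor. Let $D$ be the Levi-Civita connection of the fibers $F^m$, extended by $De_\alpha=0$. By Koszul's formula,
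\[ A_{ab\alpha}:=g(\nabla_ae_\alpha,e_b)=\tfrac12\big(\widehat{\dot h_\alpha}\big)_{ab}, \]
\[ S_{a\alpha\beta}:=g(\nabla_ae_\alpha,e_\beta)=\tfrac12D_aG_{\alpha\beta}-\tfrac12g([e_\alpha,e_\beta],e_a). \]
For a $1$-form $\omega$ we therefore have
\begin{equation}\label{eq:nabla}
\begin{split}
(\nabla_a\omega)_b&=D_a\omega_b+A_{ab}{}^\beta\omega_\beta,\\
(\nabla_a\omega)_\alpha&=D_a\omega_\alpha-A_a{}^b{}_\alpha\,\omega_b-S_{a\alpha}{}^\beta\omega_\beta.
\end{split}
\end{equation}
Our choices of horizontal distribution and of $\psi$ give
\begin{equation}\label{eq:ids}
A^a{}_{a\alpha}=0,\quad D^aA_{ab\alpha}=0,\quad\langle A_\alpha,A_\beta\rangle=\widehat q_{\alpha\beta},\quad D^aS_{a\alpha\beta}+\widehat q_{\alpha\beta}=G_{\alpha\beta}.
\end{equation}

Let $\nabla'$ be the metric connection obtained by projecting $\nabla$ to the vertical and horizontal distributions. Then
\begin{equation}\label{eq:dA}
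2\nabla'_\alpha A_\beta=\widehat{\cD_\alpha\dot h_\beta}-\Gamma(G)^\delta_{\alpha\beta}\,\widehat{\dot h_\delta},
\end{equation}
where $\Gamma(G)$ denotes the Christoffel symbols formed from $G$ and its derivatives along the $e_\alpha$. If $R^F$ is the curvature of $F^m$, the equations of Gauss and Codazzi and the mixed curvature equation of an orthogonal splitting read
\begin{align}
R_{acbd}&=R^F_{acbd}-A_{ab}{}^\alpha A_{cd\alpha}+A_{ad}{}^\alpha A_{cb\alpha},\label{eq:Gauss}\\
R_{abc\alpha}&=\nabla'_aA_{bc\alpha}-\nabla'_bA_{ac\alpha},\label{eq:Codazzi}\\
R_{a\alpha b\beta}&=-\nabla'_\alpha A_{ab\beta}-\nabla'_aS_{b\alpha\beta}-A_a{}^c{}_\alpha A_{cb\beta}-S_{a\alpha}{}^\delta S_{b\delta\beta}.\label{eq:mixed}
\end{align}

\section{Orders of tensors on $M_m$}\label{sec:orders}
Let $T$ be a covariant tensor on $M_m$, given for all large $m$. We say that $T$ has \emph{order $r$}, and write $T\in\cA^r$, if for every $l\ge0$ we have in all our frames
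\begin{equation}\label{eq:order}
|e_{\nu_1}\cdots e_{\nu_l}T_{\mu_1\dots\mu_p}|\le C_l\,m^{r-\#}.
\end{equation}
Here $\#$ is the number of \emph{different} factors to which the vertical indices among $\mu_1,\dots,\mu_p,\nu_1,\dots,\nu_l$ belong. We use the same terminology for locally defined arrays of functions. For example $\widehat t\in\cA^1$ for every tensor $t$ on $E$, so $g,A,S\in\cA^1$.

\begin{Lemma}\label{Lem:calculus}\leavevmode
\begin{enumerate}[(a)]
\item Orders add under tensor products. A smooth function of finitely many functions of order $0$, with values in a compact subset of its domain, has order $0$. In particular $G^{\alpha\beta}\in\cA^{-1}$ and $\log\theta\in\cA^0$.
\item Contracting two horizontal indices lowers the order by one. Contracting two vertical indices does not raise it. Contracting a vertical index of $T\in\cA^r$ with one of $T'\in\cA^{r'}$ gives order $r+r'-1$.
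\item The connections $\nabla$, $\nabla'$ and $D$ preserve orders, and $R\in\cA^1$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part (a) follows from the product and chain rules, and it implies the first claim of (b). Consider a vertical contraction, and let $I$ be the set of factors occurring among the free indices and the derivatives. The contraction is a sum over the factors $i$. There are boundedly many terms with $i\in I$. Each of the other terms carries an additional factor $m^{-1}$. This proves the second claim. In the third case the factor $i$ is counted in both $T$ and $T'$, so every term gains another $m^{-1}$.

The arrays $g(\nabla_\mu e_\nu,e_\lambda)$ and $g([e_\mu,e_\nu],e_\lambda)$ have order $1$ by Koszul's formula. So (c) follows from (b).
\end{proof}

By $|T|$ we always mean the Hilbert-Schmidt norm with respect to $g$. If the indices of $T$ are divided into two nonempty groups, then $T$ is also a linear map and has an operator norm.

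\begin{Lemma}\label{Lem:norms}
If $T\in\cA^0$ has at least one index, then $|T|\le C\eps$. If it has at least two, then all its operator norms are at most $C\eps^2$.

Moreover $|S|+|DG|\le C\eps$, and $|A_a{}^b{}_\alpha\omega_b|\le C\eps|\omega|$ for all $1$-forms $\omega$. The operator norm of $\Ro$ is at most $C$, and the components of $R$ with a horizontal index contribute at most $C\eps$ to it.
\end{Lemma}
\begin{proof}
Let $T\in\cA^r$, and consider its components with $j$ horizontal indices whose vertical indices belong to $\#$ different factors. There are $O(m^\#)$ of them, and in an orthonormal frame they have size $O(m^{r-\#-j/2})$. So their total norm is $O(m^{r-(\#+j)/2})$. If $\#=1$ and both groups contain a vertical index, then the corresponding linear map is block diagonal with respect to the factors. Its norm is therefore $O(m^{r-1-j/2})$. All the claims follow from these two bounds.
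\end{proof}

For an invariant symmetric $2$-tensor $f$ on $M$, we define a section $\Pi f$ of $\cK$ by
\begin{equation}\label{eq:Pi}
(\Pi f,\eta)=\frac1{4m}\fint_{F^m}\langle f,\widehat\eta\,\rangle\qquad\text{for all }\eta\in\cK.
\end{equation}
That is, we take the block of $f$ belonging to the first factor, average it over $x_2,\dots,x_m$, and project to $\ker L_h$. For sections over $B$, the notation $O(m^s)$ will mean a bound in every $C^l$-norm. If $f\in\cA^r$, then $\Pi f=O(m^{r-1})$.

\begin{Lemma}\label{Lem:Ricci}
We have $\Phi_g(0)=2(\Ric_g+g)\in\cA^0$ and
\[ \Pi\,\Phi_g(0)=-m^{-1}H+O(m^{-2}). \]
\end{Lemma}
\begin{proof}
Horizontal traces of $R$ have order $0$. So do the terms in which $S$ is contracted with $A$ or $S$ over a vertical and a horizontal index. Hence \eqref{eq:Codazzi}, \eqref{eq:mixed} and \eqref{eq:ids} give, modulo $\cA^0$,
\[ \Ric_{a\alpha}\equiv0,\qquad\Ric_{\alpha\beta}\equiv-D^aS_{a\alpha\beta}-\widehat q_{\alpha\beta}=-G_{\alpha\beta}. \]
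In the vertical directions, \eqref{eq:Gauss} and \eqref{eq:mixed} give the exact formula
\begin{equation}\label{eq:Ricvert}
\Ric_{ab}+g_{ab}=-G^{\alpha\beta}\nabla'_\alpha A_{ab\beta}-D_aD_b\log\theta-S_{a\alpha}{}^\delta S_{b\delta}{}^\alpha.
\end{equation}
All three terms have order $0$. The components of the third are $O(m^{-2})$. The second is annihilated by $\Pi$, because elements of $\cK$ are divergence free.

For the first term we use \eqref{eq:dA}. Both $mG^{\alpha\beta}$ and $\Gamma(G)$ are smooth functions of the averages over $i$ of $\psi(x_i)$ and $e_\alpha\psi(x_i)$, whose means are $\gamma$ and $\partial_\alpha\gamma$. By Taylor's formula, averaging such a function over $x_2,\dots,x_m$ gives its value at these means, up to an error $O(m^{-1})$. The same applies to its horizontal derivatives. Comparison with \eqref{eq:H} finishes the proof.
\end{proof}

\begin{Lemma}\label{Lem:nonlinear}
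If $k\in\cA^0$ and $k'\in\cA^r$ with $r\le0$, then
\[ \Phi_g(k+k')-\Phi_g(k)-L_gk'\in\cA^{r-1}. \]
\end{Lemma}
\begin{proof}
By Lemma \ref{Lem:calculus}(b), for large $m$ the Neumann series for $(g+k)^{-1}-g^{-1}$, with indices lowered by $g$, converges in each of the norms \eqref{eq:order} for $r=0$. The same holds for $k+k'$. Insert these series into \eqref{eq:Shi}. The linear part is $L_gk'$ plus contractions of $k'$ with $\Ric_g+g\in\cA^0$. Every other term of the difference contains $k'$ and at least one further factor $k$ or $k'$, possibly differentiated, and at most one factor $R$. All its factors are linked by contractions. So it has order $r-1$ by Lemma \ref{Lem:calculus}(b).
\end{proof}

\section{Application of the inverse function theorem}\label{sec:ift}
From now on the given family satisfies the hypothesis of Theorem \ref{Thm:main}. The following two propositions will be proved in sections \ref{sec:formal} and \ref{sec:linear}, respectively.

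\begin{Proposition}\label{Prop:approx}
Let $V\subset C^\infty(B;\cN)$ be a finite dimensional space with the $L^2$-norm, and let $N\ge1$. For large $m$ and all $v\in V$ with $|v|\le m^{-1}$, there are a section $\xi_v=O(m^{-1})$ of $\cN$ and an invariant tensor $k_v\in\cA^0$ such that
\[ \Phi_{g_v}(k_v)-m^{-1}\widehat v\in\cA^{-N}. \]
Here $g_v$ is the metric \eqref{eq:g} of the family deformed by $\xi_v$.

The data depend continuously on $v$, and the bounds are uniform in $v$. For each $l$, the constants $C_l$ in \eqref{eq:order} for $g_v$ and $k_v$ are independent of $N$ and $V$ once $m\ge m_0(N,V,l)$.
\end{Proposition}

Let $\|\cdot\|_{C^{j,1/2}}$ be the maximum of the H\"older norms of the components of a tensor in the product charts of $M$. Write $L'$ for the derivative of $\Phi_{g_v}$ at $k_v$.

\begin{Proposition}\label{Prop:linear}
There are a space $V$ and a number $C_0$, both independent of $N$, such that the following holds for $m\ge m_0(N)$ and $|v|\le m^{-1}$. For every invariant $f\in C^{0,1/2}$ there is a unique pair of an invariant $u\in C^{2,1/2}$ and a section $v'\in V$ with
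\[ L'u=f+\widehat{v'},\qquad u\perp\widehat V\ \text{ in }L^2(M,g_v). \]
It satisfies $\|u\|_{C^{2,1/2}}+|v'|\le m^{C_0}\|f\|_{C^{0,1/2}}$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Take $V$ from Proposition \ref{Prop:linear} and write
\[ \Phi_{g_v}(k_v+u)=m^{-1}\widehat v+f_v+L'u+Q_v(u),\qquad f_v\in\cA^{-N}. \]
All sums in \eqref{eq:Shi} have polynomially many terms in $m$. So there is a $C_1$, independent of $N$, such that for large $m$ we have $\|f_v\|_{C^{0,1/2}}\le m^{C_1-N}$ and
\[ \|Q_v(u)-Q_v(\tilde u)\|_{C^{0,1/2}}\le m^{C_1}\big(\|u\|_{C^{2,1/2}}+\|\tilde u\|_{C^{2,1/2}}\big)\|u-\tilde u\|_{C^{2,1/2}} \]
whenever $u$ and $\tilde u$ have norm at most $m^{-C_1}$.

Fix $N>2C_0+2C_1+10$. By Proposition \ref{Prop:linear} and Banach's fixed point theorem, the equation
\[ L'u=-f_v-Q_v(u)+\widehat{v'} \]
has a unique invariant solution $u\perp\widehat V$, $v'\in V$ with $\|u\|_{C^{2,1/2}}\le2m^{C_0+C_1-N}$. It satisfies $|v'|\le m^{-2}$ and depends continuously on $v$. By Brouwer's theorem, the map $v\mapsto-mv'$ has a fixed point in the ball $|v|\le m^{-1}$. For this $v$ we have $\Phi_{g_v}(k_v+u)=0$. So $g_m=g_v+k_v+u$ is smooth by elliptic regularity, and it is Einstein by Lemma \ref{Lem:soliton}.

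It remains to compute the volume. Let $t\in\cA^0$ be the vertical trace of $k_v$. By Lemma \ref{Lem:norms}, the volume density of $g_m$ with respect to $g_v$ is $e^{t/2}+O(m^{-1})$. Lemma \ref{Lem:nonlinear} gives $\Phi_{g_v}(0)+L_{g_v}k_v-m^{-1}\widehat v\in\cA^{-1}$. Taking the vertical trace and using \eqref{eq:Ricvert} and \eqref{eq:Lvv} below, we find
\[ (2-\Delta)t=2\Delta\log\theta+O(m^{-1}). \]
So $t$ has mean $O(m^{-1})$ on each fiber. Its variance is $O(m^{-1})$ too, since $|Dt|\le C\eps$ and $F^m$ has the same Poincar\'e constant as $F$. The volume formula now follows from \eqref{eq:theta} and $\xi_v\to0$.
\end{proof}

\section{Estimates for the linearized operator}\label{sec:linear}
In this section we prove Proposition \ref{Prop:linear}. We write $g=g_v$, $k=k_v$ and $g'=g+k$. Only finitely many of the bounds \eqref{eq:order} will be used. So for $m\ge m_0(N,V)$, the constants $C$ and $c$ depend neither on $N$ nor on $V$.

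Differentiate \eqref{eq:Shi}. The tensors $\nabla k$, $\nabla^2k$ and $g'^{\lambda\omega}R_{\mu\lambda\nu\omega}+g_{\mu\nu}$ have order $0$, and so does $g'^{-1}-g^{-1}$ with indices lowered. Lemma \ref{Lem:norms} therefore gives
\begin{equation}\label{eq:Lprime}
L'u=-g'^{\lambda\omega}\nabla_\lambda\nabla_\omega u-2\Ro(u)+Z(u),\qquad|Z(u)|\le C\eps^2\big(|u|+|\nabla u|\big).
\end{equation}
It also gives $|\nabla_\lambda g'^{\lambda\omega}|\le C\eps$ and $(1-C\eps^2)g\le g'\le(1+C\eps^2)g$.

\subsection{The $L^2$-estimate}
Here $\|\cdot\|$ and $\langle\!\langle\cdot,\cdot\rangle\!\rangle$ denote the $L^2$-norm and product, for the Riemannian measure of $M$ or $B$ normalized to mass one. We set $\|u\|_D^2=\|u\|^2+\|Du\|^2$, and we write $\nabla^\hor$ for the covariant derivative in horizontal directions. We split $u=u_{vv}+u_{vh}+u_{hh}$ according to the number of horizontal indices.

\begin{Lemma}\label{Lem:Garding}
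Let $u$ be invariant, and set $\sigma=(\Pi u)^\perp$ and $w=u-\widehat\sigma$. Then
\[ \langle\!\langle L'u,u\rangle\!\rangle\ge c\|w\|_D^2+c\|\nabla^\hor u\|^2-C\eps^2\|u\|^2. \]
\end{Lemma}
\begin{proof}
Put $\kappa=\Pi u$ and $u'=u_{vh}+u_{hh}$. By \eqref{eq:Pi} we have $\|\kappa\|\le C\eps\|u\|$, and hence $\|\widehat\kappa\|_D+\|\widehat\sigma\|_D\le C\|u\|$.

\smallskip
$1^\circ$\quad We first compare vertical derivatives with $D$. By \eqref{eq:nabla}, $\nabla_au=D_au+P_au+P'_au$. Here $P$ comes from the term $A_{ab}{}^\beta\omega_\beta$, and $P'$ comes from the last two terms in the second line. The tensor $Pu$ depends only on $u'$. The tensor $P'_au$ has no purely vertical component, and $|P'u|\le C\eps|u|$ by Lemma \ref{Lem:norms}. Since $|Pu|\le C|u'|$, we get
\[ |\langle\!\langle Du+Pu,P'u\rangle\!\rangle|\le C\eps\|u\|\,\|u'\|_D. \]
The product $\langle Du,Pu\rangle$ equals $2A^{ab\beta}\,D_au_{b\nu}\,u_\beta{}^\nu$. Integrate it by parts along the fibers. We have $D^aA_{ab\alpha}=0$, $|DG|+|D\theta|\le C\eps$ and $|A^{ab\beta}u_{b\nu}|\le C\eps|u|$. So $\langle\!\langle Du,Pu\rangle\!\rangle$ obeys the same bound.

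Finally, $|Pu|^2\ge2\,\widehat q^{\,\alpha\beta}u_{\alpha\nu}u_\beta{}^\nu-C\eps^2|u'|^2$. Substituting $\widehat q=G-\frac12\Delta G$ and integrating by parts gives $\|Pu\|^2\ge\|u'\|^2-C\eps\|u'\|_D^2$. Altogether,
\begin{equation}\label{eq:step1}
\|\nabla u\|^2\ge\|\nabla^\hor u\|^2+\|Du_{vv}\|^2+\tfrac12\|u'\|_D^2-C\eps^2\|u\|^2.
\end{equation}

\smallskip
$2^\circ$\quad By \eqref{eq:Gauss} and Lemma \ref{Lem:norms},
\begin{equation}\label{eq:step2}
\begin{split}
-2\langle\Ro u,u\rangle\ge{}&-2\langle\Ro^Fu_{vv},u_{vv}\rangle+2G^{\alpha\beta}\langle A_\alpha,u\rangle\langle A_\beta,u\rangle\\
&-C\eps|u||u'|-C\eps^2|u|^2.
\end{split}
\end{equation}
The fiber average of $\langle A_\alpha,u\rangle$ is $2m(\dot h_\alpha,\kappa)$. By Jensen's inequality, the integral of the second term on the right is therefore at least $cm\|\kappa^\top\|^2\ge c'\|\widehat{\kappa^\top}\|_D^2$.

\smallskip
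$3^\circ$\quad Next, we show that
\begin{equation}\label{eq:step3}
\|Du_{vv}\|^2-2\langle\!\langle\Ro^Fu_{vv},u_{vv}\rangle\!\rangle\ge c\|u_{vv}-\widehat\kappa\|_D^2-C\eps^2\|u\|^2.
\end{equation}
Let $u^{ij}$ be the block of $u_{vv}$ belonging to the factors $i$ and $j$. For $i\ne j$ there is no curvature term, and $\|Du^{ij}\|\ge c\|u^{ij}\|$ because $F$ has no parallel $1$-forms.

For $u^{ii}$, integrate first over $x_i$. As a function of $x_i$ alone, $\theta$ is constant up to $O(\eps^2)$. So up to an error $C\eps^2\|u^{ii}\|_D^2$, the $x_i$-derivatives and the curvature term give the quadratic form of $L_h$. Since $L_h\ge0$, this controls, in $H^1$ of the $i$-th factor, the part of $u^{ii}$ orthogonal to $\ker L_h$. The part in $\ker L_h$ is a function on $F^{m-1}$ with mean $\kappa$. Its deviation from $\kappa$ is controlled by the remaining derivatives, by the Poincar\'e inequality on $F^{m-1}$. Summing over $i$ and $j$ gives \eqref{eq:step3}.

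\smallskip
$4^\circ$\quad Inequalities \eqref{eq:step1}--\eqref{eq:step3} prove the Lemma with $L_g$ in place of $L'$. By \eqref{eq:Lprime} and an integration by parts,
\[ \langle\!\langle L'u,u\rangle\!\rangle\ge\langle\!\langle L_gu,u\rangle\!\rangle-C\eps^2\big(\|u\|^2+\|\nabla u\|^2\big)-C\eps\fint_M\big|d|u|^2\big|. \]
We have $\|\nabla u\|\le C(\|w\|_D+\|\nabla^\hor u\|+\|u\|)$. The tensor $D\widehat\sigma$ is block diagonal, so the $1$-form $\langle D\widehat\sigma,u\rangle$ has norm at most $C|\sigma||u|$. Together with $|DG|\le C\eps$ and $\|\sigma\|\le C\eps\|u\|$, this yields
\[ \fint_M\big|d|u|^2\big|\le C\|u\|\big(\|w\|_D+\|\nabla^\hor u\|+\eps\|u\|\big). \]
So the additional terms can be absorbed.
\end{proof}

\begin{Lemma}\label{Lem:coercive}
There is a finite dimensional space $V\subset C^\infty(B;\cN)$ such that for large $m$ and all invariant $u\perp\widehat V$ we have $\langle\!\langle L'u,u\rangle\!\rangle\ge\eps^2\|u\|^2$.
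\end{Lemma}
\begin{proof}
Let $V$ be spanned by the eigensections of $\nabla^*\nabla$ on $\cN$ with eigenvalue at most $\Lambda$. Since $\xi_v=O(\eps^2)$, our identification of normal bundles is an isometry up to $O(\eps^2)$.

Differentiate \eqref{eq:Pi} along $e_\alpha$, for a fixed local section $\eta$. The fiber volume is preserved, and $|e_\alpha|$, $|\widehat\eta|$ and $|\nabla_{e_\alpha}\widehat\eta|$ are at most $C\sqrt m$. Hence
\[ \|\sigma\|_{H^1(B)}\le C\big(\|\nabla^\hor u\|+\eps\|u\|\big). \]
If $\theta$ were equal to $1$, the condition $u\perp\widehat V$ would say that $\sigma\perp V$. By \eqref{eq:theta} and \eqref{eq:Pi}, it implies that the projection of $\sigma$ to $V$ has norm at most $C_\Lambda\eps^2\|u\|$. Therefore
\[ \Lambda\|\sigma\|^2\le C\|\nabla^\hor u\|^2+(C\eps^2+C_\Lambda\eps^4)\|u\|^2. \]
On the other hand, $\eps^2\|u\|^2\le C\|\sigma\|^2+2\eps^2\|w\|^2$. So Lemma \ref{Lem:Garding} gives
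\[ \langle\!\langle L'u,u\rangle\!\rangle\ge(c\Lambda-C-C_\Lambda\eps^2)\,\eps^2\|u\|^2+(c-C\Lambda\eps^2)\|w\|^2. \]
Choose first $\Lambda$ and then $m$ large.
\end{proof}

\subsection{From $L^2$ to H\"older norms}\label{subsec:sup}
We need two facts about the dependence of standard estimates on $m$.

\begin{Lemma}\label{Lem:Schauder}
We have $\|u\|_{C^{2,1/2}}\le m^C\big(\|L'u\|_{C^{0,1/2}}+\sup|u|\big)$.
\end{Lemma}
\begin{proof}
On $\IR^n$, differentiating the Gaussian kernel in $j\in\{2,3\}$ unit directions gives
\[ \sup|\partial^je^{s\Delta}f|\le Cn^{1/4}s^{1/4-j/2}[f]_{1/2} \]
with an absolute constant $C$. Integrating in $s$, and splitting the integral at the square of the distance between two points, shows that the Schauder constant of the Euclidean Laplacian is polynomial in $n$.

In our charts $L'$ has scalar principal part. The $C^1$-norms of its coefficients, its ellipticity constant and the number of its terms are at most $m^C$. So we may freeze the coefficients on balls of radius $m^{-C}$, and the usual cutoff and interpolation argument loses only powers of $m$.
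\end{proof}

Let $\mathsf P$ be the normalized Riemannian measure of $\widehat h+m\gamma$. By \eqref{eq:theta}, it is uniformly equivalent to that of $g$. For $z\ge0$ set $\Ent(z)=\int z\log\big(z/\!\int z\,d\mathsf P\big)\,d\mathsf P$.

\begin{Lemma}\label{Lem:LSI}
For all positive $C^1$-functions $z$ on $M$,
\[ \Ent(z^2)\le C\int|dz|^2\,d\mathsf P+C\log m\int z^2\,d\mathsf P. \]
\end{Lemma}
\begin{proof}
Assume $\int z^2\,d\mathsf P=1$, and define $\zeta$ on $B$ by $\zeta^2=\fint_{F^m}z^2$. Then $\Ent(z^2)$ is the average of the entropies on the fibers, plus the entropy of $\zeta^2$ on $B$. The fibers of $E$ satisfy a logarithmic Sobolev inequality with a uniform constant, and $F^m$ satisfies it with the same constant (\cite{Gro}, \cite[Chapter 5]{BGL}). This bounds the first part.

By the inequalities of Jensen and Sobolev on $B$, the second part is at most
\[ C\log\big(2+\|d\zeta\|^2\big)\le m^{-1}\|d\zeta\|^2+C\log m. \]
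Since the $e_\alpha$ preserve the fiber volume and have length at most $C\sqrt m$, we have $\|d\zeta\|^2\le Cm\int|dz|^2\,d\mathsf P$.
\end{proof}

\begin{Lemma}\label{Lem:sup}
We have $\|u\|_{C^{2,1/2}}\le m^C\big(\|L'u\|_{C^{0,1/2}}+\|u\|\big)$.
\end{Lemma}
\begin{proof}
Set $z=|u|^2+\|L'u\|_{C^{0,1/2}}^2+\|u\|^2$. By \eqref{eq:Lprime} and the bound on $\Ro$,
\[ -g'^{\lambda\omega}\nabla_\lambda\nabla_\omega z\le Cz. \]
Multiplying by $z^{p-1}$ with $p\ge2$ and integrating by parts gives $\int|dz^{p/2}|^2\,d\mathsf P\le Cp\int z^p\,d\mathsf P$. So by Lemma \ref{Lem:LSI}, the $L^p(\mathsf P)$-norms of $z$ satisfy
\[ \frac{d}{dp}\log\|z\|_p=\frac{\Ent(z^p)}{p^2\int z^p\,d\mathsf P}\le\frac Cp+\frac{C\log m}{p^2}. \]
Hence $\|z\|_p\le(pm)^C\|z\|_2$. The case $p=4$, together with $\|z\|_2\le\|z\|_1^{1/3}\|z\|_4^{2/3}$, gives $\|z\|_2\le m^C\|z\|_1$. So $\|z\|_{m^2}\le m^C\|z\|_1$.

By Lemma \ref{Lem:Schauder} we have $|dz|\le m^C\sup z$. Thus $z\ge\frac12\sup z$ on a ball of radius $m^{-C}$, which has measure at least $m^{-C'm}$. It follows that
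\[ \sup z\le2m^{C'/m}\|z\|_{m^2}\le m^C\|z\|_1. \]
Now apply Lemma \ref{Lem:Schauder} once more.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:linear}]
By \eqref{eq:Lprime} we have $\langle\!\langle L'u,u\rangle\!\rangle\ge\frac12\|\nabla u\|^2-C\|u\|^2$. With Lemma \ref{Lem:coercive}, this gives $\langle\!\langle L'u,u\rangle\!\rangle\ge c\eps^2\|u\|_{H^1}^2$ for invariant $u\perp\widehat V$. The Lax-Milgram theorem provides a unique weak solution $(u,v')$, with $\|u\|_{H^1}\le Cm\|f\|$. Testing the equation against $\widehat{v'}$ shows that $|v'|\le m^2\|f\|$ for large $m$. Elliptic regularity and Lemma \ref{Lem:sup} give the claim.
\end{proof}

\section{Approximate solutions of arbitrary order}\label{sec:formal}
This section contains the proof of Proposition \ref{Prop:approx}. All tensors are invariant. We start with an arbitrary immersed family and its metric \eqref{eq:g}. To leading order, $L_g$ acts along the fibers and is triangular:

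\begin{Lemma}\label{Lem:leading}
For $k\in\cA^r$ we have, modulo $\cA^{r-1}$,
\begin{align}
(L_gk)_{vv}&\equiv L_{\widehat h}k_{vv}+2G^{\alpha\beta}\langle A_\alpha,k_{vv}\rangle A_\beta,\label{eq:Lvv}\\
(L_gk)_{vh}&\equiv(D^*D+1)k_{vh}+T_1(k_{vv}),\label{eq:Lvh}\\
(L_gk)_{hh}&\equiv(2-\Delta)k_{hh}+T_2(k_{vv},k_{vh}).\label{eq:Lhh}
\end{align}
Here $L_{\widehat h}$ is the operator of the product $F^m$, and $T_1,T_2$ are linear operators which preserve orders.
\end{Lemma}
\begin{proof}
By Lemma \ref{Lem:calculus}(b), we may discard the horizontal trace of $\nabla^2k$. We may also discard every term in which $A$, $S$ or $R$ is contracted with a tensor of order $r$ over both a vertical and a horizontal index, or over two horizontal ones. In particular, only $k_{vv}$ contributes to $\Ro(k)$. The last term of \eqref{eq:Gauss} contributes order $r-1$, and the other two give the curvature terms of \eqref{eq:Lvv}.

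Now compute $\nabla^a\nabla_ak$ by applying \eqref{eq:nabla} twice. Since $A$ is trace free and divergence free, the vertical slots of $k$ contribute nothing beyond $D^aD_ak$. A horizontal slot $\alpha$ contributes
\[ -\big(D^aS_{a\alpha\beta}+\langle A_\alpha,A_\beta\rangle\big)G^{\beta\delta}k_{\delta\nu}, \]
together with terms involving only components of $k$ with fewer horizontal indices. By \eqref{eq:ids}, the displayed expression equals $-k_{\alpha\nu}$.
\end{proof}

\begin{Lemma}\label{Lem:product}
Let $P$ be $2-\Delta$ on functions, $D^*D+1$ on vertical $1$-forms, or $L_{\widehat h}$ on vertical symmetric $2$-tensors. Let $f\in\cA^r$, and assume in the last case that $\Pi f=0$. Then $Pu=f$ has a solution $u\in\cA^r$, which depends linearly on $f$.
\end{Lemma}
\begin{proof}
The invariant elements of $\ker L_{\widehat h}$ are the tensors $\widehat\kappa$ with $\kappa\in\cK$. So in all three cases $u=\int_0^\infty e^{-sP}f\,ds$ is a solution.

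We first estimate vertical derivatives. Consider the block $f^I$ of $f$ whose indices belong to a set $I$ of factors, so that $|I|\le2$. Suppose that the derivatives involve, apart from factors in $I$, exactly the factors in a set $I'$. On this block, $e^{-sP}$ is the tensor product of a heat operator on $F^I$ with the scalar heat operators of all other factors. We may subtract from $f^I$ its mean in each of the variables in $I'$, since this does not change the derivative in question. By \eqref{eq:order} and the Poincar\'e inequality, the result has norm at most $C_lm^{r-|I|-|I'|}$ in the Hilbert space $\bigotimes_{i\in I\cup I'}H^l(F)$, uniformly in the remaining variables.

The heat operators in the remaining variables are averages, so they do not increase this bound. The heat operator in the variables $I\cup I'$ has norm at most $C_le^{-cs}$, with one exception: $P=L_{\widehat h}$, $I=\{i\}$, $I'=\emptyset$, and the component of $f^I$ in $\ker L_h$. That component is a function on $F^{m-1}$ with mean $\Pi f=0$. By the case $|I'|=1$, after time $s$ its oscillation in each single variable is at most $Ce^{-cs}m^{r-2}$. So it is bounded by $Ce^{-cs}m^{r-1}$. Sobolev embedding on $F^{I\cup I'}$ and integration in $s$ now give \eqref{eq:order} for vertical derivatives.

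For horizontal derivatives we use
\[ P(\mathcal L_{e_\alpha}u)=\mathcal L_{e_\alpha}f-[\mathcal L_{e_\alpha},P]u. \]
On the block $u^I$, the commutator is a sum over $i$ of differential operators in $x_i$. For $i\notin I$ these have no term of order zero. As in Lemma \ref{Lem:calculus}(b), the commutator therefore preserves the bounds for vertical derivatives. In the third case, differentiating $\Pi u=0$ shows that $\Pi(\mathcal L_{e_\alpha}u)$ is bounded by $Cm^{r-1}$. So the first part of the proof bounds $\mathcal L_{e_\alpha}u$. Higher horizontal derivatives follow in the same way by induction.
\end{proof}

\begin{Lemma}\label{Lem:step}
For every symmetric $2$-tensor $f\in\cA^r$ there is a $k\in\cA^r$, depending linearly on $f$, with
\[ L_gk-f+\widehat{(\Pi f)^\perp}\in\cA^{r-1}. \]
\end{Lemma}
\begin{proof}
By Lemma \ref{Lem:product}, we can solve $L_{\widehat h}k_0=f_{vv}-\widehat{\Pi f}$. Write $\widehat{(\Pi f)^\top}=t^\beta A_\beta$, where $t=O(m^{r-1})$ is a vector field on $B$. We look for
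\[ k_{vv}=k_0+G^{\alpha\beta}\omega_\alpha A_\beta \]
with a horizontal $1$-form $\omega\in\cA^r$. We have $L_{\widehat h}A_\beta=0$, and products of two gradients have lower order by Lemma \ref{Lem:calculus}(b). So modulo $\cA^{r-1}$, the operator \eqref{eq:Lvv} maps the second summand to $G^{\alpha\beta}\omega'_\alpha A_\beta$, where
\[ \omega'=-\Delta\omega+(\Delta G+2\widehat q\,)G^{-1}\omega=(2-\Delta)\omega \]
by \eqref{eq:g}. It therefore suffices to solve
\[ (2-\Delta)\omega_\alpha=G_{\alpha\beta}t^\beta-2\langle A_\alpha,k_0\rangle, \]
and the right hand side has order $r$. After that we determine $k_{vh}$ from \eqref{eq:Lvh}, and then $k_{hh}$ from \eqref{eq:Lhh}. Lemma \ref{Lem:product} applies to each of these equations, since $D$ acts trivially on horizontal indices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:approx}]
$1^\circ$\quad Let $\xi$ range over a $C^1$-small set of sections of $\cN$ which is bounded in every $C^l$, and let $g$ be the metric of the deformed family. We construct $k(\xi)\in\cA^0$ and a section $\sigma(\xi)$ of $\cN$ such that
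\begin{equation}\label{eq:formal}
\Phi_g(k(\xi))-m^{-1}\widehat{\sigma(\xi)}\in\cA^{-N},\qquad\sigma(\xi)=-H(\xi)+O(m^{-1}).
\end{equation}
Suppose that $\Phi_g(k)=m^{-1}\widehat\sigma+f$ with $f\in\cA^r$ and $r\le0$. By Lemma \ref{Lem:Ricci}, this holds with $k=0$, $\sigma=0$ and $r=0$. Let $k'$ be the tensor which Lemma \ref{Lem:step} assigns to $f$. Replace $k$ by $k-k'$ and $\sigma$ by $\sigma+m(\Pi f)^\perp$. By Lemma \ref{Lem:nonlinear}, the new error has order $r-1$. After $N$ steps we obtain the first part of \eqref{eq:formal}. The second part follows from Lemma \ref{Lem:Ricci}, because all steps after the first change $\sigma$ by $O(m^{-1})$.

All bounds are uniform in $\xi$, and they can be differentiated with respect to $\xi$. Indeed, a segment $\xi+\tau\eta$ of such sections defines a family over $B\times[0,1]$. Let $e_\tau$ be the horizontal lift of $\partial_\tau$. The proofs in section \ref{sec:orders} and in this section remain unchanged if we allow $e_\tau$ among the differentiating fields in \eqref{eq:order}. So the derivative of $\sigma+H$ in any direction $\eta=O(1)$ is $O(m^{-1})$.

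\smallskip
$2^\circ$\quad It follows that for $\xi=O(m^{-1})$ and $\eta=O(m^{-j})$ with $j\ge1$,
\[ \sigma(\xi+\eta)=\sigma(\xi)-J\eta+O(m^{-j-1}). \]
Since $H(0)=0$ and $|v|\le m^{-1}$, we have $\sigma(0)-v=O(m^{-1})$. Set $\xi_0=0$ and
\[ \xi_{j+1}=\xi_j+J^{-1}\big(\sigma(\xi_j)-v\big). \]
By induction, $\xi_j=O(m^{-1})$ and $\sigma(\xi_j)-v=O(m^{-j-1})$. So $\xi_v=\xi_N$ and $k_v=k(\xi_N)$ have the required property, and they depend continuously on $v$.

Finally, $\xi_v\to0$ in $C^\infty$, and $k_v$ differs from the result of the first step in $1^\circ$ by a tensor of order $-1$. So for large $m$, the constants $C_l$ of $g_v$ and $k_v$ do not depend on $N$ or $V$.
\end{proof}

\end{document}
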